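\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\na}{\nabla}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\Bry}{\mathrm{Bry}}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{On the curvature of four-dimensional Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a four-dimensional Ricci shrinker has bounded curvature if, outside a compact set, it is Hermitian, or has half nonnegative isotropic curvature, or satisfies $\det W^+>0$. Each statement extends the theorem of Li and Wang on K\"ahler surfaces. We deduce them from a criterion valid for all oriented four-dimensional shrinkers: the curvature is unbounded if and only if the product of a line and the Bryant soliton is a blowup limit at infinity.
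\end{abstract}

\tableofcontents

\section{Introduction}

A Ricci shrinker $(M,g,f)$ consists of a complete connected Riemannian manifold and a smooth function with
\begin{equation}\label{sol}
\Rc+\na^2f=\tfrac12g,\qquad R+|\na f|^2=f.
\end{equation}
Shrinkers model the singularities of the Ricci flow. Much of their structure theory requires a curvature bound, and it is a basic question when such a bound is automatic.

In dimension four, Munteanu and Wang \cite{MW} showed that it suffices to bound $R$. Li and Wang \cite[Theorem 1.2]{LW} bounded $R$ on every K\"ahler Ricci shrinker surface, which made the classification in \cite{BCCD} unconditional. Their theorem has since been extended within K\"ahler geometry. Li and Zhang \cite{LZ2} proved $R\le C_n$ in every complex dimension $n$; see \cite{LOQW} for the full curvature of threefolds. Xie \cite{Xi} proved that almost-K\"ahler shrinkers of real dimension four are K\"ahler. For general four-dimensional shrinkers, the description of the geometry at infinity in \cite{LZ1} assumes that $R$ is bounded.

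Here we obtain the curvature bound without a K\"ahler structure. Let $A=2W^++\frac R6I$, acting on self-dual two-forms, and let $a_1\le a_2\le a_3$ be its eigenvalues.

\begin{thm}[\textbf{Main result}]\label{main}
An oriented Ricci shrinker $(M^4,g,f)$ has bounded sectional curvature if one of the following conditions holds outside a compact set.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The metric is Hermitian with respect to some complex structure.
\item The largest eigenvalue of $W^+$ is simple. This holds if $\det W^+>0$.
\item The metric has half nonnegative isotropic curvature, that is, $a_1+a_2\ge0$.
\item There is a Killing field which preserves $f$ and vanishes only at critical points of $f$.
\end{enumerate}
The same conclusion holds if a two-torus acts effectively and isometrically on $M$.
\end{thm}

A nonflat K\"ahler Ricci shrinker surface has $(a_1,a_2,a_3)=(0,0,R/2)$ and carries the Killing field $J\na f$. Hence each of (i)--(iv) separately recovers the theorem of Li and Wang. The non-K\"ahler shrinker $\R\times S^3$ satisfies (i), (iii) and (iv). Shrinkers satisfying (iii) were studied by Cao and Xie \cite{CX}, and the condition $\det W^+>0$ comes from Wu's work on Einstein manifolds \cite{Wu}.

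Let $\Bry$ be the three-dimensional Bryant soliton, up to scale. We say that $M$ has a \emph{cap at infinity} if there are points $x_i$ with $R(x_i)\to\infty$ and $R(x_i)/f(x_i)\to0$ such that $(M,R(x_i)g,x_i)$ converges smoothly to $\R\times\Bry$.

\begin{thm}[\textbf{Criterion for bounded curvature}]\label{crit}
An oriented four-dimensional Ricci shrinker has bounded curvature if and only if it has no cap at infinity.
\end{thm}

We do not prove that every four-dimensional shrinker has bounded curvature. Theorem \ref{crit} reduces that conjecture to excluding a single model, and Theorem \ref{main} lists the cases in which we can exclude it. Both rest on the next result, where $g(t)$ is the Ricci flow generated by the shrinker.

\begin{thm}[\textbf{Canonical neighborhood theorem}]\label{can}
Let $(M^4,g,f)$ be an oriented Ricci shrinker, and suppose that $Q_i=R(x_i)>0$ satisfies $(Q_i+Q_i^{-1})/f(x_i)\to0$. Then a subsequence of $(M,Q_ig(t/Q_i),x_i)_{t\le0}$ converges smoothly to $\R\times N$, where $N$ is a three-dimensional $\kappa$-solution. The functions $(Q_i/f(x_i))^{1/2}(f-f(x_i))$ converge to the coordinate on $\R$.
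\end{thm}

The K\"ahler case is \cite[Theorem 1.3(B)]{LW}, and we take the construction of the $\R$-factor from there. A version for bounded $R$ is \cite[Theorem 8.8]{LZ1}.

\begin{proof}[Outline of proof of Theorem \ref{crit}]
Without caps, the region $\frac12\le R\le\sigma f$ is almost cylindrical for small $\sigma$. Let $\theta(x)$ be the value of $\log f$ at which the gradient line from $x$ reaches $\{R\ge\sigma f\}$. A Liouville theorem on $\R^2\times S^2$ shows that the top eigenform of $W^+$ is almost parallel along necks on such lines, with a summable error. This gives $|\na\theta|\le Cf^{-1/2}$. So if one gradient line in an end reaches $\{R\ge\sigma f\}$, all of them do, which contradicts the growth of $f$.
\end{proof}

\begin{proof}[Outline of proof of Theorem \ref{main}]
We exclude caps. Around the tip of a cap, the top eigenform of $W^+$ has nonzero degree and the joint level sets of $f$ and $R$ are two-spheres. This settles every case except (iii). Under (iii), a barrier argument gives $a_1+a_2\ge cR$ on the cap, which is false on $\Bry$.
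\end{proof}

Section 2 collects identities and known estimates. Sections 3, 4 and 5 prove Theorems \ref{can}, \ref{crit} and \ref{main}, respectively. The appendix contains what we need from the theory of $\mathbb F$-convergence.

\section{Preliminaries}

We fix an oriented shrinker $(M^4,g,f)$, which we may assume noncompact and nonflat. Constants $c,C>0$ may depend on it. By \cite{Ch}, $R>0$, and by \cite{CZ},
\begin{equation}\label{growth}
|2\sqrt f-d(p,\cdot)|\le C
\end{equation}
for a fixed point $p$. Put $y=R/f\in(0,1]$. Let $\Phi_\tau$ be the flow of $\na f$, and denote differentiation along it by a dot. With $\Delta_f=\Delta-\na_{\na f}$,
\begin{equation}\label{dot}
\dot f=f-R,\qquad \dot R=\Delta R+2|\Rc|^2-R,\qquad\Delta_ff=2-f.
\end{equation}
For $t<1$ set $\pi_t=\Phi_{-\log(1-t)}$. Then $g(t)=(1-t)\pi_t^*g$ is a Ricci flow. The function $F=(1-t)f\circ\pi_t$ satisfies, with respect to $g(t)$,
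\begin{equation}\label{F}
\partial_tF=-(1-t)R,\quad \na^2F=\tfrac12g(t)-(1-t)\Rc,\quad|\na F|^2=F-(1-t)^2R.
\end{equation}

Let $B:\Lambda^-\to\Lambda^+$ be the off-diagonal block of the curvature operator, normalized as $A$ is. We write
\[
T=\tr A=R/2,\qquad u=a_1+a_2,\qquad E=BB^*-A^2.
\]
Let $\square=D_t-\Delta$, where $D_t$ is the time derivative in an evolving orthonormal frame. Hamilton's equation \cite{Ha86} on a Ricci flow, and its form on the shrinker, are
\begin{equation}\label{A}
\square A=A^2+2A^\#+BB^*,\qquad \Delta_fA=A-A^2-2A^\#-BB^*.
\end{equation}
Here $A^\#$ has the eigenvectors of $A$, with eigenvalues $a_2a_3,a_1a_3,a_1a_2$.

Suppose that a curvature tensor satisfies $\Rm(e,\cdot,\cdot,\cdot)=0$ for a unit vector $e$. Identify $e^\perp$ with $\Lambda^+$ by $X\mapsto\sqrt2(e\wedge X)^+$. For unit $X$, the number $A(X,X)$ is then the sectional curvature of the plane orthogonal to $e$ and $X$. Moreover,
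\begin{equation}\label{split}
E=0,\qquad \Rc\text{ has the eigenvalues }0,\ a_1+a_2,\ a_1+a_3,\ a_2+a_3.
\end{equation}

A \emph{$\kappa$-solution} is a complete nonflat ancient flow with bounded nonnegative curvature operator which is $\kappa$-noncollapsed at all scales. In dimension two it is round \cite{Pe}. In dimension three we have the following.

\begin{thm}[\cite{Br,BDS,ABDS}]\label{kappa}
A three-dimensional $\kappa$-solution is a quotient of the round $S^3$, of the round $\R\times S^2$, of $\Bry$, or of Perelman's solution. In the last two cases there are points $(p_k,t_k)$ with $t_k\to-\infty$ and $|t_k|R(p_k,t_k)\to\infty$, around which the rescaled solution converges to $\Bry$.
\end{thm}

Recall that $\Bry$ is rotationally symmetric and positively curved. Away from the tip, $\na R\ne0$ and the distance spheres are strictly convex. The ratio of the radial to the tangential sectional curvature tends to zero at infinity.

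\begin{thm}[{\cite[Theorem 22]{LW20}, \cite[Theorem 1.6]{LW23}}]\label{pl}
There are $\kappa,\epsilon,C>0$ with the following properties for all $x\in M$, $t<1$ and $r>0$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $R\le r^{-2}$ on $B_t(x,r)$, then $|B_t(x,r)|\ge\kappa r^4$.
\item If $|\Rm|\le r^{-2}$ on $B_t(x,r)$, then $|\Rm|\le Cr^{-2}$ on $B_t(x,r/2)$ at all times $t'<1$ with $|t'-t|\le\epsilon r^2$.
\end{enumerate}
\end{thm}

Let $\rho(x)=\sup\{r:|\Rm|\le r^{-2}\text{ on }B(x,r)\}$. This function is $1$-Lipschitz. By (b) and Shi's estimates, $|\na^k\Rm|\le C_k\rho^{-2-k}$.

\begin{lem}\label{steady}
If $f(x_i)\to\infty$ and $y(x_i)\to0$, then $\rho(x_i)^2f(x_i)\to\infty$.
\end{lem}

\begin{proof}
By \cite[Theorem 3.4]{LW} and its proof, $(M,f(x_i)g,x_i)$ subconverges to a steady soliton orbifold, smoothly away from isolated points. Either the limit is flat $\R^4$ and the convergence is smooth, or the limit has $R>0$. In the second case there are points $x_i'$ at bounded rescaled distance from $x_i$ with $y(x_i')\ge\delta>0$. Then \cite[Proposition 3.8]{LW} gives $R\ge c(\delta,D)f(x_i')$ on $B(x_i',Df(x_i')^{-1/2})$ for each $D$ and large $i$. This contradicts $y(x_i)\to0$. Neither quoted result assumes that $M$ is K\"ahler.
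\end{proof}

\section{Canonical neighborhood theorem}

Call a sequence of points and scales $(x_i,r_i)$ \emph{admissible} if $r_i/\rho(x_i)$ is bounded and $(r_i^2+r_i^{-2})/s_i\to0$, where $s_i=f(x_i)$. For such a sequence put
\[
g_i(t)=r_i^{-2}g(r_i^2t),\quad \xi_i=\frac{F(\cdot,r_i^2t)-s_i}{r_i\sqrt{s_i}},\quad
\alpha_i=\frac{r_i}{\sqrt{s_i}},\quad\gamma_i=\frac{1-r_i^2t}{r_i\sqrt{s_i}}.
\]
Then $\alpha_i,\gamma_i\to0$ locally uniformly in $t$, and \eqref{F} becomes
\begin{equation}\label{xi}
\partial_t\xi_i=-\gamma_iR,\quad\na^2\xi_i=\tfrac12\alpha_ig_i-\gamma_i\Rc,\quad|\na\xi_i|^2=1+\alpha_i\xi_i-\gamma_i^2R.
\end{equation}

A \emph{local limit} is a connected, possibly incomplete, smooth limit of spacetime regions of the flows $g_i$, at one point of which $\xi_i$ stays bounded. For example, if $r_i\le\rho(x_i)$, Theorem \ref{pl} gives a local limit of $B_{g_i(0)}(x_i,1/2)\times(-\epsilon,0]$. Local limits have two properties.

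First, by \eqref{xi}, $\xi_i$ subconverges to a time-independent function with parallel unit gradient. So the limit locally splits off a line and satisfies \eqref{split}. Also $F/s_i=1+\alpha_i\xi_i\to1$.

Second, each point $(z,t)$ of the limit again comes from an admissible sequence. Indeed, let $z_i\to z$ and put
\begin{equation}\label{move}
x_i'=\pi_{r_i^2t}(z_i),\qquad r_i'=r_i(1-r_i^2t)^{-1/2}.
\end{equation}
Then $(M,r_i'^{-2}g,x_i')$ is isometric to $(M,g_i(t),z_i)$, and $(r_i'^2+r_i'^{-2})/f(x_i')=(1+o(1))(\alpha_i^2+\gamma_i^2)$. If $\Rm(z,t)\neq0$, then $(x_i',\rho(x_i'))$ is admissible too.

We also use the local limit $\RR$ of Proposition \ref{Flim}. Its time slices $\RR_t$, $t<0$, are connected, and almost all of them are complete.

\begin{lem}\label{scale}
There is $c>0$ such that $\liminf R(x_i)\rho(x_i)^2\ge c$ whenever $(x_i,\rho(x_i))$ is admissible.
\end{lem}

\begin{proof}
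Otherwise a diagonal argument gives such a sequence with $R(x_i)\rho(x_i)^2\to0$. Take $r_i=\rho(x_i)$. By the strong maximum principle, $R\equiv0$ on the local limit around $(x_i,0)$. Choose $t\in(-\epsilon,0)$ with $\RR_t$ complete. By Proposition \ref{Flim}(a), $R$ vanishes at a point of $\RR_t$. The strong maximum principle now shows that $\RR_t$ is Ricci-flat. It splits off a line, so it is flat. Thus $g_i(t)$ is almost flat on arbitrarily large balls about $x_i$. By Theorem \ref{pl}(b) the same is true of $g_i(0)$, contrary to $r_i=\rho(x_i)$.
\end{proof}

The next proof uses an extremal sequence, as in White's convexity theorem \cite{Wh}.

\begin{lem}\label{pos}
Every local limit has nonnegative curvature operator.
\end{lem}

\begin{proof}
Let $\mu$ be the supremum of $\limsup(-a_1/T)(x_i)$ over all admissible sequences $(x_i,\rho(x_i))$. It suffices to show $\mu\le0$. Suppose $\mu>0$. By Lemma \ref{scale}, $\mu$ is finite, and a diagonal sequence attains it. On the local limit of this sequence, $T>0$ and $A+\mu TI\ge0$ in a backward neighborhood of the base point. At the base point $a_1=-\mu T$. Evaluating \eqref{A} on the null vector and using \eqref{split}, we find
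\[
0\ge T\big(2a_1^2+2a_2a_3+\mu(T^2+|A|^2)\big)=2a_2^2(a_3-a_1)+2a_3^2(a_2-a_1).
\]
The right side is positive because $a_1<0<a_3$. This is a contradiction.
\end{proof}

\begin{lem}\label{slice}
If $(x_i,r_i)$ is admissible, every complete smooth pointed limit of $(M,r_i^{-2}g,x_i)$ has bounded curvature.
\end{lem}

\begin{proof}
By Theorem \ref{pl}(b), such a limit is a time slice of a local limit. So it is $\R\times N$ with $N$ nonnegatively curved. If it is nonflat, Lemma \ref{scale} gives $R\ge c\rho^{-2}$ on it.

Suppose that $N$ has unbounded curvature. Point picking and Toponogov's theorem give points $z_j\to\infty$ in $N$, with $R(z_j)\to\infty$, around which the rescalings of $N$ converge to $\R\times\Sigma$. Here $\Sigma$ is a complete nonflat surface. By a diagonal argument, $\R^2\times\Sigma$ is also the limit of an admissible sequence. Hence $R\ge c\rho^{-2}$ on it. By noncollapsing, each disc $B(z,\rho(z)/10)\subset\Sigma$ has total curvature at least a fixed positive constant.

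The Cohn-Vossen inequality therefore bounds the number of disjoint discs of this form. For a maximal disjoint family, the discs $B(z,\rho(z)/2)$ cover $\Sigma$. So $\Sigma$ is compact and $\max\rho\le C\min\rho$, and
\[
R\le C/\mathrm{Area}(\Sigma),
\]
where $C$ depends only on $M$.

By Theorem \ref{pl}(b), the limit extends backward for a time $c\,\mathrm{Area}(\Sigma)$. The extension splits off $\R^2$, by Lemma \ref{pos} and the strong maximum principle of \cite{Ha86}. The same estimate applies to its earlier slices, whose areas are larger. Repeating this, we extend $\Sigma$ to a $\kappa$-solution. As $M$ is oriented, $\Sigma$ is a round sphere. Thus $N$ contains arbitrarily accurate necks of arbitrarily small radius. A complete noncompact manifold of nonnegative curvature has no such necks \cite[Proposition 2.2]{ChZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{can}]
Let $r_i=\rho(x_i)\le CQ_i^{-1/2}$. By Lemma \ref{steady} the sequence is admissible, and by Lemma \ref{scale}, $r_i^{-2}$ is comparable to $Q_i$.

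Let $\RR_{t_0}$ be complete. It has bounded curvature by Lemma \ref{slice}. By Proposition \ref{Flim}(b), it evolves for a short time as a complete flow of bounded curvature. This flow fills the slices of $\RR$, since they are connected. Let $[t_0,t_1)$, with $t_1\le0$, be the maximal interval on which $\RR$ is a complete flow with curvature bounded on compact subintervals.

There is a point $z$ of this flow near which the curvature stays bounded as $t\nearrow t_1$. If $t_1<0$, take the worldline of any point of $\RR_{t_1}$. If $t_1=0$, take a limit of the points $x_i$, which exists by Proposition \ref{Flim}(a) and completeness. In particular $|B_t(z,1)|\ge c$ for $t$ near $t_1$.

For a flow with nonnegative curvature operator, this volume bound implies $|\Rm|\le C(D)$ on $B_t(z,D)$, for each $D$ and all $t$ near $t_1$ \cite[Corollary 11.6]{Pe}. By pseudolocality, $B_t(z,D-1)$ survives to time $t_1$, and its metric changes by a factor close to $1$ if $t$ is close to $t_1$. So the slice at $t_1$ is complete. If $t_1<0$, Lemma \ref{slice} and Proposition \ref{Flim}(b) then contradict maximality. Hence $t_1=0$, and Theorem \ref{pl}(b), applied to $g_i$ on these balls, extends the smooth convergence to $t=0$. The final slice is complete and has bounded curvature by Lemma \ref{slice}.

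Since $t_0$ can be arbitrarily negative, the limit is ancient. It is nonflat, noncollapsed and nonnegatively curved, and $\lim\xi_i$ splits off a line. Its curvature is bounded on compact time intervals, hence globally by the Harnack inequality \cite{Ha93}.
\end{proof}

\begin{prop}\label{der}
There is $\sigma_0\in(0,1/10)$ such that, wherever $y\le\sigma_0$ and $f\ge\sigma_0^{-1}$, we have $|\na^k\Rm|\le C_k(1+R)^{1+k/2}$ and
\begin{gather}
|E|\le C(1+R)^{5/2}f^{-1/2},\qquad|\na E|\le C(1+R)^3f^{-1/2},\label{E}\\
\Rc\ge\min\{0,u\}-C(1+R)^{3/2}f^{-1/2}.\label{Rc}
\end{gather}
\end{prop}

\begin{proof}
By Lemmas \ref{steady} and \ref{scale}, no sequence has $f\to\infty$, $y\to0$ and $\rho^2(1+R)\to0$. This gives the derivative bounds.

Let $e=\na f/|\na f|$, and write $\Rm=\Rm'+\Rm''$, where $\Rm'$ is obtained by projecting all arguments to $e^\perp$. By \eqref{sol}, $\Rm(\na f,\cdot,\cdot,\cdot)$ is a skew-symmetrization of $\na\Rc$. So $|\na f|\Rm''$ is linear in $\na\Rc$, with coefficients polynomial in $e$. Since $|\na^2f|/|\na f|\le C(1+R)^{1/2}$, we get
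\[
|\na^k\Rm''|\le C(1+R)^{(3+k)/2}f^{-1/2},\qquad k=0,1.
\]
Now apply \eqref{split} to $\Rm'$.
\end{proof}

\section{Shrinkers without caps}

A cap at infinity forces unbounded curvature. To prove the converse, we assume throughout this section that $M$ has no cap at infinity.

\begin{lem}\label{cyl}
Every $N$ arising in Theorem \ref{can} is a quotient of the round $S^3$ or $\R\times S^2$.
\end{lem}

\begin{proof}
Otherwise take $(p_k,t_k)$ from Theorem \ref{kappa}. For fixed $k$, the corresponding points $x_i'$ in \eqref{move} satisfy $y(x_i')\to0$ and
\[
R(x_i')=(r_i^{-2}+|t_k|)R_{g_i(t_k)}(z_i)\ge\tfrac12|t_k|R(p_k,t_k)
\]
for large $i$. A diagonal sequence gives a cap at infinity.
\end{proof}

On the two models, $\Delta R+2|\Rc|^2$ equals $\frac23R^2$ and $R^2$. So we can fix $\sigma\le\sigma_0/2$ such that, on $U=\{R\ge\frac12,\ y\le\sigma\}$,
\begin{equation}\label{U}
0.6R^2\le\Delta R+2|\Rc|^2\le1.1R^2,\qquad\lambda\le R/8.
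\end{equation}
Here $\lambda\ge0$ is the negative part of the least Ricci eigenvalue. We may also require that each point of $U$ is either a \emph{neck point}, where $|a_1|,|a_2|\le T/10$, or a \emph{round point}, where $a_1\ge T/4$.

Fix a regular value $s_0>20/\sigma$ of $f$. Put $M_0=\{f>s_0\}$ and $\ell=\log(fR)$. By \eqref{dot} and \eqref{U}, on $U\cap M_0$ we have $\ell>0$ and
\begin{equation}\label{ode}
\dot\ell\ge R/2,\qquad \dot R<0\ \text{ if }R=\tfrac12,\qquad \dot R>0\text{ and }\dot y\ge Ry/2\ \text{ if }R\ge20.
\end{equation}
Hence the subsets $\{R\le\frac12\}$ and $\{y\ge\sigma\}$ of $M_0$ are disjoint and forward invariant, and orbits cross $\{y=\sigma\}$ transversally.

Let $\Omega$ be the set of $x\in M_0$ whose forward orbit meets $\{y\ge\sigma\}$. Let $x^*=\Phi_{\tau^*}(x)$ be the first such point, and define
\[
\theta(x)=\log f(x^*),\qquad\Omega_0=\Omega\cap\{y<\sigma\}\subset U.
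\]
Then $\Omega$ is open and contains $M_0\cap\{R\ge20\}$. The function $\theta$ is locally Lipschitz, and it is constant along orbits in $\Omega_0$. As $\dot f\ge f/2$ on $\Omega_0$, we have $\tau^*\le2\theta$. Consequently,
\begin{equation}\label{closed}
\text{if }x_j\in\Omega,\ x_j\to x\in M_0\text{ and }\sup_j\theta(x_j)<\infty,\text{ then }x\in\Omega.
\end{equation}
Along any orbit segment in $\Omega_0$, and for any $b>0$,
\begin{equation}\label{sum}
\int Ry^b\,d\tau\le C_b.
\end{equation}
Indeed, $f$ grows exponentially while $R<20$, and afterwards $(y^b)^{\textstyle\cdot}\ge bRy^b/2$.

The function $\theta$ plays the role of a singular time. We shall bound its gradient; compare the estimate of Colding and Minicozzi \cite{CM} for singular times of mean curvature flow.

\begin{lem}\label{grad}
On $\Omega_0$ we have $\sqrt f\,|\na\theta|\le C\exp\int_0^{\tau^*}\lambda\circ\Phi_\tau\,d\tau$.
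\end{lem}

\begin{proof}
Let $X$ be a unit vector at $x$ and $Y=d\Phi_{\tau^*}(X)$. By \eqref{sol}, $|Y|\le\exp(\tau^*/2+\int\lambda\,d\tau)$. By \eqref{sum},
\[
\tau^*=\log\frac{f(x^*)}{f(x)}+\int y\,d\tau\le\log\frac{f(x^*)}{f(x)}+C.
\]
At $x^*$ we have $R=\sigma f$, $|\na y|\le Cy\sqrt R$ and $\dot y\ge Ry/2$. Therefore
\[
|d\theta(X)|=\Big|\frac{df(Y)}f-\frac{\dot f}f\,\frac{dy(Y)}{\dot y}\Big|\le\frac{C|Y|}{\sqrt{f(x^*)}}.\qedhere
\]
\end{proof}

Near a neck point let $\omega$ be the unit top eigenform of $A$, defined up to sign. Put $P=\na\omega$ and $D=|P|/\sqrt R$. At round points put $D=0$. By Proposition \ref{der}, $D$ is bounded.

For a neck point $x$ consider the rescaled flow $g_x(t)=R(x)g((t+1)/R(x))$, defined for $t<R(x)-1$. When $R(x)>1-L^{-1}$, set
\[
\NN_L(x)=\bigcup_{-L\le t\le-1/L}\pi_{(t+1)/R(x)}\big(B(x,LR(x)^{-1/2})\big).
\]
The next lemma follows the pattern of Brendle's neck improvement theorem \cite{Br}. It uses the future of the neck as well as its past.

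\begin{lem}\label{improve}
There are $L>1$ and $\eta,C>0$ such that the following holds at every neck point $x\in\Omega_0$ with $y(x)<\eta$. The set $\NN_L(x)$ is defined and consists of neck points in $M_0\cap\{y<\sigma\}$. On it, $y\le Cy(x)$ and $|\ell-\ell(x)|\le C$. Moreover,
\begin{equation}\label{contr}
D(x)\le\tfrac14\sup_{\NN_L(x)}D+L\,y(x)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $x_i\in\Omega_0$ be neck points with $y(x_i)\to0$. For fixed $b\in[\frac12,1)$, Lemma \ref{cyl} gives $\dot R<0$ wherever $R=b$ and $f$ is large. So distant points with $R\le b$ are not in $\Omega$, and $\liminf R(x_i)\ge1$.

On $(-\infty,-1]$ the flows $g_{x_i}$ subconverge to a quotient of the cylinder $\R^2\times S^2$ with $R=1/|t|$. By Theorem \ref{pl}(b) and uniqueness of complete flows of bounded curvature, the convergence extends to all $t<0$. At the original time $t'=(t+1)/R(x_i)$ we have
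\[
R\circ\pi_{t'}=(R(x_i)-1+|t|)R_{g_{x_i}(t)},\quad e^{\ell}\circ\pi_{t'}=FR_{g(t')},\quad y\circ\pi_{t'}=(1-t')^2R_{g(t')}/F.
\]
Also $F/f(x_i)\to1$ by \eqref{xi}. This proves all assertions except \eqref{contr}, for any fixed $L$ and suitable $\eta(L)$ and $C(L)$.

Suppose that \eqref{contr} fails for all choices. Then it fails for $L=i$ at points $x_i$ with $y(x_i)<\min\{\eta(i),1/i\}$. With $m_i=\sup_{\NN_i(x_i)}D$, we get
\[
D(x_i)>m_i/4,\qquad y(x_i)^{1/2}/m_i\to0.
\]
Pull the flows back to the simply connected cylinder, where we can choose the sign of $\omega$.

\textbf{Claim 1}: $P/m_i$ subconverges to a nonzero tensor $\bar P$ on $\R^2\times S^2\times(-\infty,0)$ satisfying
\begin{equation}\label{lin}
\square\bar P_k=2\sum_jR(e_k,e_j)\bar P_j,\qquad|\bar P|\le|t|^{-1/2}.
\end{equation}

\emph{Proof of Claim 1}: Apply $\square$ to $A\omega=a_3\omega$ and project to $\omega^\perp$. Since $\square A=2A^2+2A^\#+E$,
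\[
(a_3-A)(\square\omega)^\perp=\Big(E\omega-2\sum_k(\na_kA-\na_ka_3)P_k\Big)^\perp,\qquad\langle\square\omega,\omega\rangle=|P|^2.
\]
Thus $\square\omega=G*P+G'*E$, where $G$ is linear in $\na A$. As $i\to\infty$, $G\to0$ smoothly, and $G'$ stays bounded with its derivatives. The commutation formula for $\square$ and $\na$ on a Ricci flow (see \cite{Ha93}) gives
\[
\square P_k=2\sum_jR(e_k,e_j)P_j+\na_k(G*P+G'*E).
\]
By \eqref{E}, $|E|+|\na E|=O(y(x_i)^{1/2})=o(m_i)$ on compact sets of the rescaled flows. Also $|P|/m_i\le\sqrt R$ there. Interior parabolic estimates give locally uniform subconvergence to a solution of \eqref{lin}. Its norm at the base point is at least $1/4$.

\textbf{Claim 2}: Every $\omega^\perp$-valued solution of \eqref{lin} vanishes.

\emph{Proof of Claim 2}: We repeatedly use the following consequence of the maximum principle: a nonnegative subsolution of the heat equation, bounded on compact time intervals, vanishes if its supremum tends to zero as $t\to-\infty$.

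On the cylinder, $X\mapsto\sqrt2(e\wedge X)^+$ is a parallel identification of $TS^2$ with $\omega^\perp$, for a fixed unit vector $e\in\R^2$. For a flat direction $k$ we have $\square\bar P_k=0$, so $\bar P_k=0$. What remains is an endomorphism of $TS^2$ with
\[
\square\bar P=|t|^{-1}\big((\tr\bar P)I-\bar P^*\big).
\]
The norm of its traceless symmetric part is a subsolution, so this part vanishes. The trace and the skew part are scalars $\zeta$ with $\square\zeta=\zeta/|t|$. Hence $h=|t|\zeta$ solves the heat equation, and $|h|\le C|t|^{1/2}$.

The average $\bar h$ of $h$ over $S^2$ solves the heat equation on $\R^2$. Interior estimates give $|\na^2\bar h|\le C|t|^{-1/2}$, so $\na^2\bar h=0$. Being bounded on each slice, $\bar h$ is constant in space, and then in time. Letting $t\to0$ gives $\bar h=0$.

The first nonzero eigenvalue of the sphere is $1/|t|$. So the average $H$ of $h^2$ over $S^2$ satisfies $(\partial_t-\Delta_{\R^2})H\le-2H/|t|$. Thus $H/t^2$ is a subsolution bounded by $C/|t|$, and $h=0$.

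The two claims contradict each other, which proves \eqref{contr}.
\end{proof}

\begin{prop}\label{lip}
On $\Omega$ we have $\sqrt f\,|\na\theta|\le C$.
\end{prop}

\begin{proof}
Where $y>\sigma$ we have $\theta=\log f$, so only $\Omega_0$ matters. By \eqref{U} and \eqref{ode}, $\int\lambda\,d\tau\le\ell(x^*)/4\le\theta/2$. Hence Lemma \ref{grad} gives
\begin{equation}\label{hyp}
\sqrt f\,|\na\theta|\le Ke^{\beta\theta}\quad\text{on }\Omega
\end{equation}
for some $K\ge1$ and $\beta\in(0,1]$. We show that \eqref{hyp} implies the same estimate with $(K,\beta)$ replaced by $(C_0\sqrt K,\beta/2)$. All constants below, including $C_0\ge1$, are independent of $K$ and $\beta$. Iteration then proves the proposition with $C=C_0^2$.

On $\Omega_0$ define
\[
w=Ke^{\beta\theta-\ell/2},\qquad Z=y+w.
\]
Let $x\in\Omega_0$ be a neck point with $Z(x)<\eta'$, where $\eta'\le\eta$ is small. On $B(x,LR(x)^{-1/2})$ we have $f\ge f(x)/4$. Follow a radial geodesic in this ball for as long as it stays in $\Omega$ and $\theta\le\theta(x)+1$. By \eqref{hyp}, $\theta$ changes by at most $6Lw(x)<1$. In view of \eqref{closed}, the whole ball lies in $\Omega$, and $\theta\le\theta(x)+1$ on it. Since $\theta$ is constant along orbits, Lemma \ref{improve} yields
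\begin{equation}\label{nbhd}
\NN_L(x)\subset\Omega_0,\qquad Z\le C_1Z(x)\ \text{ on }\NN_L(x),
\end{equation}
for some $C_1>1$.

Let $m(s)$ be the supremum of $D$ on $\Omega_0\cap\{Z\le s\}$, or zero if this set is empty. Then $m$ is bounded. By \eqref{contr} and \eqref{nbhd},
\[
m(s)\le\tfrac14m(C_1s)+Ls^{1/2}\qquad(s<\eta').
\]
Choose $b\in(0,\frac14]$ with $C_1^{2b}\le2$. Iterating this inequality gives $m(s)\le Cs^{2b}$.

Thus $|P|\le CR^{1/2}Z(x)^{2b}$ on $B(x,R(x)^{-1/2})$. On this ball $|\na^2P|\le CR^{3/2}$, so interpolation gives $|\na P|\le CRZ^b$ at $x$. Next,
\[
R(e_j,e_k)\omega=\na_jP_k-\na_kP_j,
\]
and curvature acts on $\Lambda^+$ by the cross product with its self-dual part. Contracting with the two lower eigenforms of $A$ gives $|a_1|+|a_2|\le C|\na P|$. By \eqref{Rc}, $\lambda\le CRZ^b$ at $x$. This bound also holds at round points by \eqref{Rc}, and where $Z\ge\eta'$ by \eqref{U}. So on all of $\Omega_0$,
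\[
\lambda\le CRy^b+R\min\{\tfrac18,Cw^b\}.
\]
Along an orbit, $\ell_1=2\log(Ke^{\beta\theta})$ is constant and $w=e^{(\ell_1-\ell)/2}$. By \eqref{ode} and \eqref{sum},
\[
\int_0^{\tau^*}\lambda\,d\tau\le C+2\int_0^\infty\min\{\tfrac18,Ce^{b(\ell_1-\ell)/2}\}\,d\ell\le C+\frac{\ell_1}4.
\]
Lemma \ref{grad} now gives $\sqrt f|\na\theta|\le C_0\sqrt Ke^{\beta\theta/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
By Proposition \ref{lip} and \eqref{closed}, a path in $M_0$ which starts in $\Omega$ stays in $\Omega$. So $\Omega$ is a union of components of $M_0$. Suppose that it contains an unbounded component $V$.

Minimizing segments from $p$ to a divergent sequence in $V$ subconverge to a ray, which eventually lies in $V$ by \eqref{growth}. Since $|\na(2\sqrt f)|^2=1-y$, \eqref{growth} also forces $\liminf y=0$ along this ray. Thus there are points $x_j\in V\cap\Omega_0$ with $f(x_j)\to\infty$. Their backward orbits stay in $\Omega_0$ until they meet the compact set $V\cap\{f=s_0+1\}$. The function $\theta$ is bounded on that set, whereas $\theta(x_j)\ge\log f(x_j)\to\infty$. This is a contradiction.

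Hence $R<20$ on every unbounded component of $M_0$. As $s_0$ is a regular value, $M_0$ has finitely many components. So $R$ is bounded, and Proposition \ref{der} bounds $|\Rm|$.
\end{proof}

\section{Proof of the main theorem}

Case (iii) needs a pinching estimate. It is an analogue of Hamilton's preservation of Ricci pinching in dimension three \cite{Ha82}. It requires no information about the region where $R$ is comparable to $f$, beyond the sign of $u$.

\begin{prop}\label{pinch}
Let $V$ be an unbounded component of a set $\{f>s\}$, and suppose that $u\ge0$ on $V$. Then either $u\equiv0$ on $V$, or there is $c>0$ such that $\liminf(u/T)(x_i)\ge c$ for all $x_i\in V$ with $R(x_i)\to\infty$ and $y(x_i)\to0$.
\end{prop}

\begin{proof}
Put $q=a_1^2+a_2^2$ and $\LL=\Delta_f-1+2a_3$. Note that $0<a_3\le T$ on $V$. Given $x$, extend the two lower eigenforms $\omega_1,\omega_2$ at $x$ by radial parallel transport. Then $\tilde u=A(\omega_1,\omega_1)+A(\omega_2,\omega_2)\ge u$, with equality at $x$. By \eqref{A},
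\begin{equation}\label{Lu}
\LL\tilde u\le-q\quad\text{at }x.
\end{equation}
By the strong maximum principle, either $u\equiv0$ or $u>0$ on $V$. Assume the latter. Taking the trace in \eqref{A} gives
\begin{equation}\label{LT}
\LL T=-u^2-q-\tr E\ge-3q-\tr E.
\end{equation}
For a constant $K$, define
\[
v=(1+T)^{3/2}f^{-1/2},\qquad\psi=(1+f^{-1/4})T-f^{-1/3}-Kv.
\]

\textbf{Claim}: There are $\delta\in(0,\sigma_0)$, $K>0$ and $s_1>\max\{s,1\}$ such that $y\le\delta$ and $\LL\psi>-6q$ at every point of $V$ where $f\ge s_1$, $\psi>0$ and $u\le\delta T$.

\emph{Proof of Claim}: We first work where $y\le\sigma_0$ and $f$ is large. By \eqref{dot}, $\Delta_ff^{-b}=bf^{-b}+O(f^{-b-1})$. Proposition \ref{der} and \eqref{LT} give
\begin{align*}
\LL\big((1+f^{-1/4})T\big)&\ge-6q-C_2(1+T)v+\tfrac15Tf^{-1/4},\\
\LL(-f^{-1/3})&\ge(\tfrac12-2T)f^{-1/3}.
\end{align*}
Adding these, we get for large $f$
\begin{equation}\label{Lpsi}
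\LL\psi\ge-6q+\tfrac12(1+T)f^{-1/3}-C_2(1+T)v-K\LL v.
\end{equation}
Furthermore,
\[
\frac{\LL v}v=\frac32\,\frac{T-T^2-|B|^2}{1+T}+\frac34\,\frac{|\na T|^2}{(1+T)^2}+2a_3+O(1).
\]
In particular $|\LL v|\le C(1+T)v$.

Consider a sequence with $T\to\infty$, $y\to0$ and $u/T\to0$. The $\kappa$-solution given by Theorem \ref{can} has a zero Ricci eigenvalue, so it is locally a cylinder. Hence $|B|^2/T^2\to1$, $a_3/T\to1$ and $|\na T|^2/T^3\to0$. It follows that $\LL v/((1+T)v)\to-1$. So there is $\delta\in(0,\sigma_0)$ with
\[
\LL v\le-\tfrac12(1+T)v\quad\text{if }T\ge\delta^{-1},\ y\le\delta,\ u\le\delta T.
\]
Choose $K\ge2C_2$ with $8K^{-2}\le\delta$. If $\psi>0$ and $f\ge1$, then $Kv<2T$, so $y<8K^{-2}\le\delta$. If $T\ge\delta^{-1}$, the last two terms of \eqref{Lpsi} have nonnegative sum. If $T\le\delta^{-1}$, they are $O(f^{-1/2})$, and the positive term dominates them for large $f$. This proves the claim.

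Choose $0<c\le\delta/2$ such that $u\ge c\psi$ on the compact set $V\cap\{f=s_1\}$. We show that $u\ge c\psi$ on $V\cap\{f\ge s_1\}$. If not, then since $\psi\le2T\le f$, the function $(c\psi-u)e^{-f/2}$ attains a positive maximum $m$ at an interior point $x$. There $\psi>0$ and $u<2cT\le\delta T$, so the claim applies.

The function $c\psi-\tilde u-me^{f/2}$ has a local maximum equal to zero at $x$. On the other hand, $\LL e^{f/2}\le(R-f/4)e^{f/2}\le0$ at $x$. By \eqref{Lu} and the claim,
\[
0\ge\LL(c\psi-\tilde u-me^{f/2})>-6cq+q\ge0,
\]
which is impossible. Finally, $\psi/T\to1$ whenever $R\to\infty$ and $y\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In the torus case we first average $f$ over the torus and add a constant, so that $f$ is invariant and \eqref{sol} holds.

Suppose that the curvature is unbounded. By Theorem \ref{crit} there is a cap at infinity, with base points $x_i$. Since $f(x_i)\to\infty$, the approximations of any compact subset of $\R\times\Bry$ leave every compact subset of $M$.

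\textbf{Cases (i) and (ii)}: In case (i) we pass to a subsequence and reverse the orientation if necessary, so that it is the complex orientation near $x_i$. Let $\mathcal B\subset\{0\}\times\Bry$ be a closed ball about the tip, and identify $\Lambda^+|_{\mathcal B}$ with $T\mathcal B$ as in Section 2. Let $\nu$ be the outward unit normal. If $\mathcal B$ is large, then in operator norm
\begin{equation}\label{hedge}
|A/T-\nu\otimes\nu|<1/10\quad\text{on }\partial\mathcal B.
\end{equation}
For large $i$ we transplant $\mathcal B$, and this identification, to $M$. Inequality \eqref{hedge} persists.

There is a continuous unit section $\varphi$ of $\Lambda^+$ over $\mathcal B$: the normalized fundamental form in case (i), and a top eigenform in case (ii). We claim that $\langle\varphi,\nu\rangle\neq0$ on $\partial\mathcal B$. In case (ii) this follows at once from \eqref{hedge}.

In case (i), integrability gives $\na_XY\in T^{1,0}$ for sections $X,Y$ of $T^{1,0}$. Since $T^{1,0}$ is isotropic, $\Rm(X,Y,X,Y)=0$. Equivalently, the quadratic form of $A$ is constant on the unit circle of $\varphi^\perp$. If $\varphi\perp\nu$, this circle contains both $\nu$ and a vector orthogonal to $\nu$, contrary to \eqref{hedge}.

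Hence $\varphi|_{\partial\mathcal B}$ is homotopic to $\nu$ or $-\nu$ through nonvanishing sections. It therefore has degree $\pm1$. This is impossible, since $\varphi$ extends over $\mathcal B$.

\textbf{Case (iii)}: After passing to a subsequence, all $x_i$ lie in one component $V$ as in Proposition \ref{pinch}. Then on $\R\times\Bry$ either $u\equiv0$ or $u\ge cT$ everywhere. Both are false, because $u>0$ there and $u/T\to0$ at the infinity of $\Bry$.

\textbf{Case (iv) and the torus case}: A distance sphere in $\{0\}\times\Bry$ is a regular joint level set of $R$ and the coordinate on $\R$. By Theorem \ref{can}, it is the smooth limit of two-spheres $S_i\subset M$, each a component of a level set of $(f,R)$ on which $df$ and $dR$ are independent. For large $i$, $S_i$ is not totally geodesic.

A Killing field which preserves $f$ also preserves $R$, so it is tangent to $S_i$. It must then vanish somewhere on $S_i$, contrary to (iv).

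If a two-torus acts, it preserves $S_i$. Some circle subgroup then fixes $S_i$ pointwise, because a two-torus cannot act almost effectively on $S^2$. The components of the fixed set of this circle are totally geodesic and have dimension at most two. So $S_i$ is totally geodesic, a contradiction.
\end{proof}

\appendix
\section{Limits in the $\mathbb F$-topology}

We use Bamler's theory \cite{Ba1,Ba2}, in the form established for shrinkers in \cite{LW23}. The following statement is essentially contained in the proof of \cite[Theorem 4.6]{LW}, in the part that does not use the complex structure.

\begin{prop}\label{Flim}
Let $(x_i,r_i)$ be admissible, with $r_i\le\rho(x_i)$. A subsequence of the flows $g_i$ has a local limit $\RR$, a Ricci flow spacetime over $(-\infty,0)$ with nonempty connected slices, with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item For each $t\in(-\epsilon,0)$, some point of $\RR_t$ is a subsequential limit of points of $B_{g_i(0)}(x_i,1/4)\times\{t\}$.
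\item If $B_t(z,r)$ is relatively compact in $\RR_t$ and $|\Rm|\le r^{-2}$ on it, then $B_t(z,r/4)$ survives in $\RR$, with $|\Rm|\le Cr^{-2}$, for all $t'<0$ with $|t'-t|\le cr^2$.
\item $\RR_t$ is complete for almost every $t<0$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Theorems 6.10 and 6.12]{LW23}, restated in \cite[Appendix A]{LW}, a subsequence of the flows based at $(x_i,0)$ $\mathbb F$-converges to a metric flow $\mathcal X$, with $\mathcal X_{t<0}=\RR\sqcup\mathcal S$. The convergence is smooth on $\RR$. Each $\RR_t$ is connected and has completion $\mathcal X_t$. The singular set $\mathcal S$ has parabolic Minkowski dimension at most $2$. The densities of the conjugate heat kernel measures $\nu^i_t$ based at $(x_i,0)$ converge smoothly to the density of a probability measure on $\RR_t$.

(a) By Theorem \ref{pl}, the reduced distance $l$ from $(x_i,0)$ is bounded on $B_{g_i(0)}(x_i,1/4)\times\{t\}$, and the volume of this set is bounded below. The heat kernel is at least $(4\pi|t|)^{-2}e^{-l}$ by \cite[Theorem 16]{LW20}. So this set has $\nu^i_t$-measure at least $c(t)>0$. It therefore meets the approximations of a compact subset of $\RR_t$ of measure greater than $1-c(t)/2$. This proves (a). Since $\xi_i$ is bounded on these sets by \eqref{xi}, $\RR$ is a local limit.

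(b) Apply Theorem \ref{pl}(b) to the approximating balls. Limits of parabolic neighborhoods with uniformly bounded curvature lie in the regular part; see \cite[Section 9]{Ba1} and \cite[Section 15]{Ba2}.

(c) The limit of $\xi_i$ on $\RR$ is time-independent and has parallel unit gradient. By \cite[Theorem 15.50]{Ba2}, applied as in Claim 3 of the proof of \cite[Theorem 4.6]{LW}, we have $\mathcal X_{t<0}=\R\times\mathcal X'$ and $\mathcal S=\R\times\mathcal S'$. So $\mathcal S'$ has parabolic Minkowski dimension at most $1$. A parabolic ball of radius $r$ occupies a time interval of length at most $2r^2$. Hence the set of singular times has Hausdorff dimension at most $1/2$. At every other time, $\RR_t=\mathcal X_t$ is complete.
\end{proof}

\begin{thebibliography}{LOQW}
\small
\bibitem[ABDS]{ABDS} S. Angenent, S. Brendle, P. Daskalopoulos, N. Sesum, \emph{Unique asymptotics of compact ancient solutions to three-dimensional Ricci flow}, Comm. Pure Appl. Math. 75 (2022).
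\bibitem[Ba1]{Ba1} R. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023).
\bibitem[Ba2]{Ba2} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem[BCCD]{BCCD} R. Bamler, C. Cifarelli, R. Conlon, A. Deruelle, \emph{A new complete two-dimensional shrinking gradient K\"ahler-Ricci soliton}, Geom. Funct. Anal. 34 (2024).
\bibitem[Br]{Br} S. Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. 225 (2020).
\bibitem[BDS]{BDS} S. Brendle, P. Daskalopoulos, N. Sesum, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. 226 (2021).
\bibitem[CX]{CX} H.-D. Cao, J. Xie, \emph{Four-dimensional complete gradient shrinking Ricci solitons with half positive isotropic curvature}, arXiv:2211.09091.
\bibitem[CZ]{CZ} H.-D. Cao, D. Zhou, \emph{On complete gradient shrinking Ricci solitons}, J. Differential Geom. 85 (2010).
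\bibitem[Ch]{Ch} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).
\bibitem[ChZ]{ChZ} B.-L. Chen, X.-P. Zhu, \emph{Ricci flow with surgery on four-manifolds with positive isotropic curvature}, J. Differential Geom. 74 (2006).
\bibitem[CM]{CM} T. Colding, W. Minicozzi, \emph{The singular set of mean curvature flow with generic singularities}, Invent. Math. 204 (2016).
\bibitem[Ha82]{Ha82} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
\bibitem[Ha86]{Ha86} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).
\bibitem[Ha93]{Ha93} R. Hamilton, \emph{The Harnack estimate for the Ricci flow}, J. Differential Geom. 37 (1993).
\bibitem[LOQW]{LOQW} F. Li, J. Ou, Y. Qu, G. Wu, \emph{Curvature estimates for gradient shrinking Ricci solitons}, arXiv:2611.11799.
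\bibitem[LW20]{LW20} Y. Li, B. Wang, \emph{Heat kernel on Ricci shrinkers}, Calc. Var. Partial Differential Equations 59 (2020).
\bibitem[LW23]{LW23} Y. Li, B. Wang, \emph{Heat kernel on Ricci shrinkers (II)}, arXiv:2301.08430.
\bibitem[LW]{LW} Y. Li, B. Wang, \emph{On K\"ahler Ricci shrinker surfaces}, arXiv:2301.09784.
\bibitem[LZ1]{LZ1} Y. Li, J. Zhang, \emph{Gromov--Hausdorff limits of noncollapsed K\"ahler--Ricci flows and the geometry of Ricci shrinkers}, arXiv:2607.25644.
\bibitem[LZ2]{LZ2} Y. Li, J. Zhang, \emph{Scalar curvature bounds and tangent cones for K\"ahler--Ricci shrinkers}, arXiv:2610.05643.
\bibitem[MW]{MW} O. Munteanu, J. Wang, \emph{Geometry of shrinking Ricci solitons}, Compos. Math. 151 (2015).
\bibitem[Pe]{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem[Wh]{Wh} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003).
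\bibitem[Wu]{Wu} P. Wu, \emph{Einstein four-manifolds with self-dual Weyl curvature of nonnegative determinant}, Int. Math. Res. Not. (2021).
\bibitem[Xi]{Xi} J. Xie, \emph{K\"ahlerity of complete almost-K\"ahler gradient shrinking Ricci solitons}, arXiv:2609.00840.
\end{thebibliography}

\end{document}
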